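# Modular duality for quantum character varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Langlands duality for the rank one quantum character varieties of closed surfaces. At dual levels $q=e^{\pi i b^2}$ and $q^\vee=e^{\pi i/b^2}$, the holonomic objects of $\int_S\operatorname{Rep}_qSL_2$ and of $\int_S\operatorname{Rep}_{q^\vee}PGL_2$ form dual abelian categories, compatibly with mapping classes. The duality sends a module to its solutions in a space of distributions for the modular double. The main step is a duality for all holonomic modules over quantum tori of arbitrary rank. It shows that their category depends only on the elliptic curve defined by the quantum parameter. We also extend the duality to a large class of quantum cluster algebras and their Langlands duals.

## 1. Introduction

In [BBJ1], Ben-Zvi, Brochier and Jordan attach to an oriented surface $S$ and a reductive group $G$ a category $\int_S\operatorname{Rep}_qG$, the *quantum character variety*. It models the value on $S$ of the Kapustin–Witten gauge theory. They expect the S-duality of that theory to appear as an analytic duality between the quantum character varieties of Langlands dual groups at dual levels [BBJ1, §1.4.4]. We construct such a duality for the pair $SL_2$, $PGL_2$, on closed surfaces of every genus $g\ge1$ and at every $q$ that is not a root of unity.

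### 1.1. Holonomic objects

Let $\Sigma$ be the complement of a disk in a closed surface $S$ of genus $g$. Objects of $\int_S\operatorname{Rep}_qG$ are certain modules over the moduli algebra $A_\Sigma$, which quantizes $G^{2g}$. For $G=SL_2$ or $PGL_2$, an object is *holonomic* if it is finitely generated and has Gelfand–Kirillov dimension at most $3g$. These objects play the role of Lagrangian branes. They include the internal skein modules of 3-manifolds bounded by $S$ [JR]. We write $\operatorname{Hol}_q(S,G)$ for the category they form.

### 1.2. Summary of results

Throughout, $b$ is a complex number with $b_0:=\operatorname{Re}b>0$ and $b^2\notin\mathbb Q$. We put $q=e^{\pi ib^2}$ and $q^\vee=e^{\pi i/b^2}$.

**Theorem 1.1.** *There is an equivalence of abelian categories*
$$\operatorname{Hol}_q(S,SL_2)^{\mathrm{op}}\simeq\operatorname{Hol}_{q^\vee}(S,PGL_2).$$
*It commutes with every mapping class, up to natural isomorphism. It exchanges the decomposition of the left side by the character of the center of $SL_2$ with the decomposition of the right side by the class $w_2$.*

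The last assertion is the exchange of electric and magnetic flux. Theorem 1.1 rests on two results of independent interest.

- **Quantum tori** (Theorem 3.5). The holonomic modules over any nondegenerate quantum torus at $b$ are dual to those over the torus of the dual lattice at $1/b$. In particular, let $|\mathbf q|\neq1$, and let the torus be generated by $n$ commuting pairs with $x_iy_i=\mathbf q\,y_ix_i$. Then its category of holonomic modules depends only on the elliptic curve $\mathbb C^\times/\mathbf q^{\mathbb Z}$.
- **Cluster algebras** (Theorem 4.5). The same duality holds between a quantum cluster algebra with nondegenerate form and its Langlands dual, provided the exchange matrix can be built by mutations and by adding sources or sinks. It preserves all Ext groups.

### 1.3. Detailed overview

A quantum torus $T$ and its modular dual $T^\vee$ act by commuting operators on a space $\mathcal S'$ of distributions. The duality is $M\mapsto\operatorname{Hom}_T(M,\mathcal S')$. We must show that an arbitrary holonomic system of $q$-difference equations has enough solutions and no higher Ext groups, and that its solutions again form a holonomic module.

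We first prove that the Ext groups have countable dimension. This is a Fredholm theorem on a polyhedral decomposition of phase space. Countability lets us compute generic ranks from very general fibers, which are explicit, and the ranks then force the duality. For cluster algebras we construct one bimodule that localizes to $\mathcal S'$ in every chart. For surfaces we use Muller's cluster structure and show that the duality respects the condition that closes the puncture.

The modular double is due to Faddeev [Fa]. Its version for cluster varieties, including the Schwartz space of §4.3 and its mutation invariance for real $b$, is due to Fock and Goncharov [FG]. We give a direct proof of that invariance for complex $b$. Rieffel's Morita equivalence [Ri] is the analogue of our duality for smooth noncommutative tori, and [NW] gives the physical picture.

In one variable, the dependence on the elliptic curve underlies the analytic classification of $q$-difference equations [RSZ]. Kontsevich and Soibelman have recast that classification as a Riemann–Hilbert correspondence, as part of a conjectural picture in all dimensions (see [KS] for their program). Garoufalidis and Wheeler [GW] established a related modularity property in examples. For closed 3-manifolds, a numerical form of Langlands duality is conjectured in [Jo], and a modular form in [Pa].

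### 1.4. Outlook

Theorem 4.5 has no restriction on type. Our application to surfaces is limited to rank one because it needs a cluster structure on $A_\Sigma$ satisfying the hypothesis of that theorem. We do not identify the dual of the skein module of a given 3-manifold, and we make no claim about objects that are not holonomic.

## 2. Holonomic modules over quantum tori

Let $(V,\omega)$ be a real symplectic space of dimension $2n$, and let $L\subset V$ be a lattice on which $\omega$ is rational. The quantum torus $T=T_b(L)$ has basis $X_\xi$, $\xi\in L$, with
$$X_\xi X_\eta=e^{\pi ib^2\omega(\xi,\eta)}X_{\xi+\eta}.$$
We put $L^\vee=\{\eta:\omega(\eta,L)\subset\mathbb Z\}$ and $T^\vee=T_{1/b}(L^\vee)$. We write $\ell_\xi$ for the linear function $z\mapsto\omega(z,\xi)$.

The algebra $T$ is Noetherian, Auslander regular and Cohen–Macaulay [GL, ASZ]. In particular, for finitely generated $M$, the module $\operatorname{Ext}^n_T(M,T)$ has Gelfand–Kirillov dimension at most $n$.

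### 2.1. Ranks

For a rational Lagrangian $P\subset V$, let $T_P=\mathbb C[L\cap P]$, a commutative subalgebra of $T$. Put
$$r_P(M)=\dim_{\operatorname{Frac}T_P}\big(\operatorname{Frac}T_P\otimes_{T_P}M\big).$$
Call $M$ *holonomic* if every $r_P(M)$ is finite. Lemma 2.1(b) shows that this agrees with the usual notion [Sa].

Inverting the nonzero elements of $T_P$ turns $T$ into a crossed product of a field by $\mathbb Z^n$. The Koszul resolution of a finite-dimensional module over this crossed product gives the following fact.

> **(2.1)** Suppose $M$ is finitely generated and $r_P(M)<\infty$. Then the localization of $\operatorname{Ext}^i_T(M,T)$ vanishes for $i\ne n$. For $i=n$ it is dual to the localization of $M$.

**Lemma 2.1.**

(a) *Fix a rational symplectic basis. Every module $M\neq0$ has $r_P(M)>0$ for one of the $2^n$ coordinate Lagrangians. Hence holonomic modules have finite length.*

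(b) *A module is holonomic if and only if it is finitely generated and has Gelfand–Kirillov dimension at most $n$.*

(c) *Let $M$ be holonomic, $m\in M$, and $\rho\in L$ primitive. Let $y=X_{\pm\rho}$, and let $T^{<}$ be the span of the $X_\xi$ with $\ell_\xi(\rho)<0$. Then $\theta(y)m\in T^{<}m$ for some polynomial $\theta$ with $\theta(0)\ne0$.*

*Proof.* (a) We allow any ground field $k\supset\mathbb C$ and induct on $n$. Let $x_i,y_i$ be monomials along the basis vectors. If $M$ is not $k[y_n]$-torsion, apply the inductive hypothesis to $k(y_n)\otimes_{k[y_n]}M$ and the first $n-1$ pairs. Otherwise some $m\neq0$ is killed by an irreducible polynomial in $y_n$. The vectors $x_n^jm$ are then killed by pairwise coprime polynomials, so they are independent. Thus $M$ is not $k[x_n]$-torsion, and we argue with $x_n$ instead. The sum of the $2^n$ ranks is additive and positive, so it bounds the length.

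(b) If $M$ is finitely generated of dimension at most $n$, the coefficient of degree $n$ in its Hilbert polynomial bounds $r_P(M)$ up to a constant.

Conversely, we may assume that $M$ is simple. By (a), it is torsion free over some $T_P$. The module $M'=\operatorname{Ext}^n(\operatorname{Ext}^n(M,T),T)$ has dimension at most $n$, and by (2.1) it has the same localization as $M$. The image of $M'$ in this localization therefore meets $M$ nontrivially, so $M$ is a subquotient of $M'$.

(c) Define $T^{\le}$ in the same way as $T^<$. The quotient $N=T^{\le}m/T^{<}m$ is a module over the quantum torus of $L\cap\rho^\perp$, in which $y$ is central. Suppose $N$ is not $\mathbb C[y]$-torsion. By (a) over the field $\mathbb C(y)$, there are a Lagrangian $P\ni\rho$ and a vector $m'\in T^{\le}m$ whose class is not $T_P$-torsion. For a monomial $x\in T^<$, the vectors $x^jm'$ are independent over $T_P$, as one sees from the lowest power of $x$ in a relation. This contradicts $r_P(M)<\infty$. So some nonzero polynomial in $y$ kills the class of $m$, and we divide it by a power of $y$. ∎

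### 2.2. Resolutions adapted to a fan

By an *order* on $T^r$ we mean a total order on the monomials $X_\xi e_j$ that is invariant under translation of $\xi$. The following is the usual existence of universal Gröbner bases [MR].

**Lemma 2.2.** *Every submodule $N\subset T^r$ has a finite subset $G$ with the following property. For every order, each $f\in N$ can be reduced to zero in finitely many steps. Each step cancels the current leading term against the leading term of some $cX_\xi g$ with $g\in G$.*

*Proof.* Let $R$ be the skew polynomial ring on a basis of $L$. Homogenize $N\cap R^r$ using a central variable. Each order induces an order on the finitely many monomials of each degree, and Dickson's lemma gives a finite Gröbner basis. All initial modules have the same Hilbert function. So this set remains a Gröbner basis for every order that selects the same leading terms in it. The space of orders is compact, so finitely many such bases suffice. Dehomogenize their union. ∎

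A *weighted* free module has a function $h_j:V\to\mathbb R$ attached to each basis vector $e_j$. The weight of $X_\xi e_j$ is the function $\ell_\xi+h_j$. The weight of an element is the pointwise maximum of the weights of its monomials.

Let $M=T/J$ be holonomic, and fix a large integer $N$. Start with $F_0=T$, of weight $0$. Let $F_{i+1}$ be free on a set $G$ as in Lemma 2.2 for the kernel of the map out of $F_i$. Each $g\in G$ keeps its weight $h_g$. Stop at $F_N$. Choose a complete rational simplicial fan $\Xi$ on whose cones all these weights are linear. On each cone, $h_g$ then equals the weight of one monomial of $g$. In particular it equals $\ell_\xi$ there, for some $\xi\in L$.

Let $\sigma$ be any rational polyhedral cone contained in a cone of $\Xi$. Let $T_\sigma\subset T$ and $F_{i,\sigma}\subset F_i$ be spanned by the monomials of weight $\le0$ on $\sigma$. Then $F_{i,\sigma}$ is free over $T_\sigma$.

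**Proposition 2.3.** *Let $\rho\in\sigma\cap L$ be primitive, and put $I=T_\sigma\cap T^{<}$. The complex $F_{\bullet,\sigma}/IF_{\bullet,\sigma}$ is exact in degrees $1,\dots,N-1$. If $y=X_{\pm\rho}$ lies in $T_\sigma$, then $y$ is central in $T_\sigma/I$, and $H_0$ is killed by the element $\theta(y)$ that Lemma 2.1(c) attaches to the generator of $M$.*

*Proof.* Order the monomials first by their weight at $\rho$, then by their weight at a relative interior point of $\sigma$, and then lexicographically. On $\sigma$, the leading monomial of each $g$ has weight $h_g$. So a reduction step introduces only monomials whose weight on $\sigma$ is at most that of the cancelled term.

Reductions therefore stay inside $F_{i,\sigma}$, and likewise inside $IF_{i,\sigma}$. Both complexes are thus exact in the stated degrees, and their $H_0$ inject into $M$. This proves the exactness of the quotient.

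The monomials that survive in $T_\sigma/I$ satisfy $\omega(\rho,\xi)=0$, so $y$ is central. Finally, reduce an element $\theta(y)-r\in J$ with $r\in T^<$. The steps that cancel terms of weight zero at $\rho$ subtract elements of $J\cap T_\sigma$. The sum of these elements is congruent to $\theta(y)$ modulo $I$. ∎

## 3. Duality for quantum tori

### 3.1. Distributions

Let $\xi\mapsto\hat\xi$ be the Schrödinger representation on $L^2(\mathbb R^n)$, normalized by $[\hat\xi,\hat\eta]=\frac{i}{2\pi}\omega(\xi,\eta)$. Let $\mathcal S$ be the Fréchet space of entire functions $\varphi$ on $\mathbb C^n$ such that
$$\sup_{|\operatorname{Im}t|\le s}|\varphi(t)|e^{s|t|}<\infty\quad\text{for all }s.$$
Let $\mathcal S'\supset L^2$ be its dual. The operators $E(\zeta)=e^{2\pi\hat\zeta}$, $\zeta\in V_{\mathbb C}$, act on both spaces. They satisfy $E(\zeta)E(\zeta')=e^{\pi i\omega(\zeta,\zeta')}E(\zeta+\zeta')$. Hence
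$$X_\xi=E(b\xi),\qquad X^\vee_\eta=E(\eta/b)$$
define commuting actions of $T$ and $T^\vee$.

Let $\mathcal Vf(z)=\langle f,E(iz)g_0\rangle$, $z\in V$, be the coherent state transform with a Gaussian $g_0$. For a Lipschitz function $w$ on $V$, define the Banach space
$$\mathcal H(w)=\{f\in\mathcal S':\ \sup|\mathcal Vf|\,e^{-2\pi b_0w}<\infty\}.$$
We use the following standard facts (see [GZ]).

- $\mathcal V^*\mathcal V=1$, and $\mathcal V\mathcal V^*$ is dominated by convolution with a Gaussian.
- $\mathcal S=\bigcap_w\mathcal H(w)$ and $\mathcal S'=\bigcup_w\mathcal H(w)$. Both are invariant under the metaplectic group, so we may change the polarization freely.
- $|\mathcal VE(\zeta)f|(z)=c\,e^{2\pi\ell_{\operatorname{Re}\zeta}(z)}|\mathcal Vf|(z+v)$ for some $c>0$ and $v\in V$ depending on $\zeta$. For $\zeta=iu$ we have $c=1$ and $v=-u$. In particular, $X_\xi\mathcal H(w)=\mathcal H(w+\ell_\xi)$.
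- The inclusion $\mathcal H(w')\subset\mathcal H(w)$ is compact if $w-w'\to\infty$ at infinity.

For $c\ne0$, put $Z_c=\{s\in\mathbb C:e^{2\pi bs}=c\}$. This is a coset of $ib^{-1}\mathbb Z$, so it meets each horizontal strip in a finite set.

**Lemma 3.1.** *The operator $e^{2\pi bt_1}-c$ is surjective on $\mathcal S'$. Its kernel is $\bigoplus_{s\in Z_c}\delta_s\otimes\mathcal S'(\mathbb R^{n-1})$.*

*Proof.* By the maximum principle, division by this function is continuous on its multiples in $\mathcal S$. Surjectivity follows from the Hahn–Banach theorem.

An element $f$ of the kernel is continuous for the norm of one strip. Approximation by Gaussian convolution extends it to rapidly decreasing holomorphic functions on a slightly larger strip. So $f$ kills every $\varphi$ that vanishes on the finitely many hyperplanes $t_1=s\in Z_c$ meeting that strip. Hence $f$ has the stated form. ∎

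**Lemma 3.2.** *Let $y=E(b\rho)$ with $0\neq\rho\in V$, and suppose $b_0a\notin\operatorname{Im}Z_c$. There is $\varepsilon>0$ with the following property. Let $\mathcal H$ be an increasing union of spaces $\mathcal H(w)$ whose weights satisfy*
$$|w(z+t\rho)-w(z)-at|\le\varepsilon|t|.$$
*If $y^{1/2}=E(b\rho/2)$ preserves $\mathcal H$, then $y-c$ is bijective on $\mathcal H$.*

*Proof.* Conjugating by some $E(\zeta)$ with $\zeta\in V$, and adjusting $c$, we may assume $a=0$. The function $G(s)=e^{\pi bs}/(e^{2\pi bs}-c)$ is then holomorphic and exponentially decreasing on a strip about $\mathbb R$. So $G(s)=\int k(t)e^{2\pi its}dt$ with $k$ exponentially decreasing.

The norm of $E(it\rho)$ on $\mathcal H(w)$ is at most $e^{2\pi b_0\varepsilon|t|}$. For small $\varepsilon$, the weak integral $R=\int k(t)E(it\rho)\,dt$ is therefore bounded on $\mathcal H(w)$. It commutes with $y^{1/2}$ and satisfies $(y-c)R=y^{1/2}$. This is clear on $\mathcal S$, and follows in general by truncating $\mathcal Vf$. The inverse of $y-c$ is $c^{-1}(y^{1/2}R-1)$. ∎

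For a finite union $\sigma$ of polyhedral cones, put
$$\mathcal H_\sigma(w)=\bigcup_{C>0}\mathcal H\big(w+C\operatorname{dist}(\cdot,\sigma)\big).$$
This space depends only on $w|_\sigma$. It is preserved by $E(b\xi)$ whenever $\ell_\xi\le0$ on $\sigma$.

**Lemma 3.3.** *Let $\sigma=\bigcup_i\sigma_i$ be a finite union of polyhedral cones. Then the Čech complex*
$$0\to\mathcal H_\sigma(w)\to\bigoplus_i\mathcal H_{\sigma_i}(w)\to\bigoplus_{i<j}\mathcal H_{\sigma_i\cap\sigma_j}(w)\to\cdots$$
*is exact.*

*Proof.* Through $\mathcal V$ and $\mathcal V^*$, this complex is a retract of the corresponding complex of measurable functions on $V$. Choose measurably a cone $\sigma_{i(z)}$ nearest to $z$, and put $(hf)_{i_1\dots i_p}(z)=f_{i(z)i_1\dots i_p}(z)$. For each intersection $\tau$ of the cones, we have
$$\operatorname{dist}(z,\sigma_{i(z)}\cap\tau)\le C\big(\operatorname{dist}(z,\sigma_{i(z)})+\operatorname{dist}(z,\tau)\big)\le2C\operatorname{dist}(z,\tau),$$
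because the cones are polyhedral. So $h$ respects the growth conditions, and it is a contracting homotopy. ∎

### 3.2. The Fredholm property

**Proposition 3.4.** *If $M$ is holonomic, then $\operatorname{Ext}^i_T(M,\mathcal S')$ has at most countable dimension for every $i$.*

*Proof.* By finite length we may assume that $M$ is cyclic. Take $F_\bullet$ and $\Xi$ from §2.2, with $N>i+1$. For a function $w$ that is linear on the cones of $\Xi$, let
$$C^\bullet(w)\subset\operatorname{Hom}_T(F_\bullet,\mathcal S')$$
consist of the maps sending each $e_j$ into $\mathcal H(w+h_j)$. This is a complex of Banach spaces.

Each primitive generator $\rho$ of a ray of $\Xi$, and each choice of sign, gives a polynomial $\theta$ for $y=X_{\pm\rho}$. Call $w$ *admissible* if $\pm b_0w(\rho)\notin\operatorname{Im}Z_c$ for all roots $c$ of these polynomials. The complex $\operatorname{Hom}_T(F_\bullet,\mathcal S')$ is a countable increasing union of complexes $C(w)$ with $w$ admissible. It therefore suffices to show that $H^i(C(w))$ is finite dimensional for such $w$.

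*Step 1: lowering the weight on one ray.* Fix $\rho$. Let $\delta$ be linear on the cones of $\Xi$, with $\delta(\rho)=1$ and $\delta=0$ on the other rays. We claim that
$$H^i\big(C(w)/C(w-\varepsilon\delta)\big)=0\quad\text{for small }\varepsilon>0. \tag{3.1}$$

Cut the cones of $\Xi$ by the hyperplane $\ell_\rho=0$. For each resulting cone $\sigma$, put $Q=\mathcal H_\sigma(w)/\mathcal H_\sigma(w-\varepsilon\delta)$. By Lemma 3.3, it suffices to show that $\operatorname{Hom}_{T_\sigma}(F_{\bullet,\sigma},Q)$ is exact in degrees $\le i$.

If $\rho\notin\sigma$, then $\delta|_\sigma=0$ and $Q=0$. Otherwise $\sigma=\tau+\mathbb R_{\ge0}\rho$ with $\delta|_\tau=0$, since $\ell_\rho(\rho)=0$. One of the monomials $y=X_{\pm\rho}$ lies in $T_\sigma$. As $\omega(L,L)$ is discrete, for small $\varepsilon$ every monomial of $I$ has weight at most $-\varepsilon\delta$ on $\sigma$. Hence $IQ=0$.

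By Proposition 2.3, our complex computes Ext over $T_\sigma/I$ from a module killed by the central element $\theta(y)$. It remains to show that $\theta(y)$ is bijective on $Q$.

Extend $w|_\sigma$ and $\delta|_\sigma$ to linear functions $\tilde w$ and $\tilde\delta$ on $V$. Put $\tilde\sigma=\tau+\mathbb R\rho$. Lemma 3.3, applied to the two halves of $\tilde\sigma$, gives
$$Q\cong\mathcal H_{\tilde\sigma}(\tilde w)\big/\mathcal H_{\tilde\sigma}\big(\tilde w-\varepsilon\max(\tilde\delta,0)\big).$$
The function $\operatorname{dist}(\cdot,\tilde\sigma)$ is invariant under translation along $\rho$, and $y^{1/2}$ preserves both spaces. By Lemma 3.2 and admissibility, each factor $y-c$ of $\theta(y)$ is bijective on both spaces, hence on $Q$. This proves (3.1).

*Step 2: compactness.* Apply (3.1) to each ray in turn. We obtain a weight $w'$ with $w-w'\to\infty$ such that $H^i(C(w'))\to H^i(C(w))$ is onto. Writing $Z^i$ for cocycles, the map
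$$Z^i(w')\oplus C^{i-1}(w)\to Z^i(w)$$
is then surjective, and its first component is compact. By the theorem of L. Schwartz on compact perturbations of surjections, the image of $C^{i-1}(w)$ has finite codimension in $Z^i(w)$. ∎

### 3.3. The duality

Put $\mathbb F(M)=\operatorname{Hom}_T(M,\mathcal S')$ and $\mathbb F^\vee(N)=\operatorname{Hom}_{T^\vee}(N,\mathcal S')$.

**Theorem 3.5.** *Let $M$ be holonomic. Then $\operatorname{Ext}^i_T(M,\mathcal S')=0$ for $i>0$, and $r_P(\mathbb FM)=r_P(M)$ for all $P$. The functors $\mathbb F$ and $\mathbb F^\vee$ are mutually inverse dualities between holonomic $T$-modules and holonomic $T^\vee$-modules.*

*Proof.* We use the following observation. Let $N$ be a module of countable dimension over a commutative Laurent polynomial ring. It contains a free submodule whose quotient is torsion and countably generated. So at every point outside countably many hypersurfaces, the derived fiber of $N$ is concentrated in one degree and has dimension equal to the rank of $N$.

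Fix $P$ and a basis $\eta_j$ of $L^\vee\cap P$. Use the coordinates $t_j=\hat\eta_j$. For $t^0\in\mathbb C^n$, let $\operatorname{Kos}$ denote the Koszul cochain complex of the $n$ operators $X^\vee_{\eta_j}-e^{2\pi t_j^0/b}$. By Lemma 3.1 at $1/b$, the complex $\operatorname{Kos}(\mathcal S')$ has cohomology only in degree zero. That cohomology is spanned by the delta functions at the points of $t^0+ib\mathbb Z^n$.

Since $L$ and $L^\vee$ are dual, $L/(L\cap P)$ permutes these points simply transitively. So this cohomology is $T\otimes_{T_P}\mathbb C_\chi$, where $\chi$ is evaluation at $t^0$. Therefore
$$\operatorname{Kos}\big(\operatorname{RHom}_T(M,\mathcal S')\big)\simeq\operatorname{RHom}_T(M,T)\otimes^{\mathbb L}_{T_P}\mathbb C_\chi .$$

Take $t^0$ outside a suitable countable union of analytic hypersurfaces. By (2.1) and the observation, the right side has dimension $r_P(M)$ and lies in degree $n$. By Proposition 3.4, the observation also applies to the left side. Its cohomology in degree $n+i$ thus has dimension $r_P(\operatorname{Ext}^i_T(M,\mathcal S'))$.

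This holds for every $P$. So $\mathbb FM$ has the same ranks as $M$, and the higher Ext groups vanish by Lemma 2.1(a). The same holds for $\mathbb F^\vee$.

Both functors are therefore exact on holonomic modules. If $M$ is simple, the evaluation map $M\to\mathbb F^\vee\mathbb FM$ is nonzero because $\mathbb FM\ne0$. It is thus injective, and its cokernel has all ranks zero, so it is an isomorphism. The general case follows by induction on the length, and the other composite is symmetric. ∎

For the standard torus with $\mathbf q=e^{2\pi i\tau}$, take $\tau=b^2$. Interchanging $x_i$ and $y_i$ identifies the tori for $1/\tau$ and $-1/\tau$. The functor $\operatorname{Ext}^n_T(-,T)$ is a self-duality of the holonomic category [Sa]. Hence that category is unchanged by $\tau\mapsto-1/\tau$, as well as by $\tau\mapsto\tau+1$. This proves the assertion about elliptic curves in §1.2.

## 4. Quantum cluster algebras

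### 4.1. Seeds and their duals

A *seed* $t$ consists of $(V,\omega,L)$ as above, together with vectors $p_k\in L$, rational vectors $\xi_k$, and positive rationals $d_k$, for $1\le k\le m$. We require
$$p_k/d_k\in L^\vee,\qquad\omega(\xi_j,p_k)=d_k\delta_{jk}.$$
The *mutable coordinates* of $\xi\in V$ are the numbers $\omega(\xi,p_k)/d_k$, and $\xi$ is *frozen* if they all vanish. The mutable coordinates of the $p_k$ form the exchange matrix. Let $\tilde L\supset L$ be the group of rational vectors with integer mutable coordinates.

This is a quantum seed in the sense of [BZ], with cluster variables $x_k=X_{\xi_k}$ and with rational powers of the frozen variables adjoined. To mutate at $k$, write $p_k=p^+-p^-$, where the mutable coordinates of $p^\pm\in\tilde L$ are nonnegative and have disjoint supports. Replace $\xi_k$ by $\xi'=p^--\xi_k$. The new cluster variable is
$$x_k'=X_{\xi'}+X_{\xi'+p_k}.$$
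The groups $L$, $\tilde L$ and $\sum\mathbb Zp_k$ do not change.

Let $\tilde U$ be the algebra generated by all cluster variables and frozen monomials. The Laurent phenomenon [BZ] gives an embedding $\pi_t:\tilde U\to T_b(\tilde L)$ for each seed $t$. The algebra $\tilde U$ is graded by $\tilde L/\sum\mathbb Zp_k$. Let $U$ be the part with degrees in $L$.

A *cluster monomial* is an element $X_\xi$ of some seed such that $\xi$ has nonnegative mutable coordinates. Let $z$ be a cluster monomial of $t$, and let $u\in\tilde U$. Decompose $\pi_t(u)=\sum u_\gamma$ into eigenvectors for conjugation by $z$. Vandermonde's determinant, applied to the elements $z^{N-i}uz^i$, shows that
$$z^Nu_\gamma\in\tilde U\quad\text{for }N\gg0. \tag{4.1}$$
In particular, the powers of $z$ form an Ore set. Fix a cluster monomial $z_t\in U$ of $t$ whose mutable coordinates are all positive. Then $U[z_t^{-1}]=T$. We write $M_t=M[z_t^{-1}]$.

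The *Langlands dual seed* is $(L^\vee,\ p_k/d_k,\ \xi_k/d_k,\ 1/d_k)$, taken at the parameter $1/b$. Duality commutes with mutation. It gives algebras $U^\vee\subset\tilde U^\vee$.

### 4.2. Detecting modules in charts

Following Ladkani [La], let $\mathcal P'$ be the smallest class of exchange matrices that contains the empty matrix and is closed under mutation and under adding a source or a sink. It contains all acyclic matrices and is stable under Langlands duality.

**Lemma 4.1.** *Suppose the exchange matrix is in $\mathcal P'$. Then there is a finite set of seeds such that every $U$-module $M\neq0$ has $M_t\ne0$ for one of them.*

*Proof.* The algebra $U$ is a bimodule summand of $\tilde U$. By inducing, we may therefore assume that $M$ is a $\tilde U$-module. We invert cluster variables one at a time, keeping $M$ nonzero and deleting the corresponding indices from the matrix.

After mutating at the remaining indices, choose a source or sink $k$ whose deletion leaves a matrix in $\mathcal P'$. Then one of the commuting monomials $X_\pm=X_{p^\pm}$ acts invertibly on $M$. Put $x=x_k$, $x'=x_k'$ and $\kappa=e^{\pi ib^2d_k}$. Up to nonzero scalars,
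$$x'x=X_-+\kappa^{-1}X_+,\qquad x^Nx'^N=\prod_{j=0}^{N-1}\big(X_-+\kappa^{2j+1}X_+\big).$$
If $M[x^{-1}]=0$, choose $v\neq0$ with $xv=0$. Then $X_-v=-\kappa^{-1}X_+v$. Since $\kappa$ is not a root of unity, $x^Nx'^Nv\ne0$ for all $N$. Thus $M[x'^{-1}]\ne0$.

So we can invert $x$ or $x'$. Deleting $k$ gives the same matrix in both cases, and we continue. The process ends at one of at most $2^m$ seeds. ∎

From now on we assume this hypothesis. The algebra $U$ is then Noetherian, since a chain of ideals stabilizes in each of these finitely many charts. Call $M$ *holonomic* if $M_t$ is holonomic for these seeds.

This is equivalent to $M$ being finitely generated of Gelfand–Kirillov dimension at most $n$. Indeed, a holonomic module has finite length and embeds in $\bigoplus_tM_t$, which gives one direction. Conversely, let $t$ be any seed. For a suitable $C$, multiplication by $z_t^{Cj}$ carries the monomials of $T$ of length $j$ to products of $O(j)$ elements of a fixed finite subset of $U$. So the dimension bound passes from $M$ to $M_t$.

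### 4.3. The Schwartz space

Through $\pi_t$, both $\tilde U$ and $\tilde U^\vee$ act on $\mathcal S'$. Their homogeneous elements commute up to scalars, and $U$ commutes with $U^\vee$. Following [FG], put
$$\mathcal D_t=\{f\in L^2:\ \pi_t(u)\pi_t(u^\vee)f\in L^2\text{ for all }u\in\tilde U,\ u^\vee\in\tilde U^\vee\}.$$
This space contains $\mathcal S$ and is stable under both algebras.

Let $t'$ be the mutation of $t$ at $k$. Put $x=x_k$, $x'=x_k'$ and $a=b\sqrt{d_k}$. Choose a Schrödinger model whose first coordinate is $s=\hat p_k/\sqrt{d_k}$, and in which $x$ and $x^\vee$ translate $s$ by $ia$ and $i/a$ respectively. Every $E(\zeta)$ that commutes with $s$ is the product of a function $e^{\gamma s}$ and an operator in the other variables.

Let $\Phi(s)$ be the reciprocal of Faddeev's quantum dilogarithm with parameter $a$ [FKV]. It satisfies
$$\Phi(s+ia^{\pm1})=\big(1+e^{\pi ia^{\pm2}+2\pi a^{\pm1}s}\big)\Phi(s).$$
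Its zeros are the points $i(j+\frac12)a+i(l+\frac12)a^{-1}$ with $j,l\ge0$, and its poles are their negatives. Both $\Phi$ and $\Phi^{-1}$ are bounded on $\mathbb R$, and they grow at most exponentially at the ends of horizontal strips. The exchange relation gives
$$\pi_t(x'^N)=X_{\xi'}^N\,\frac{\Phi(s+iNa)}{\Phi(s)},\qquad\pi_{t'}(x')=X_{\xi'},\qquad\pi_{t'}(x)=X_{\xi_k}\,\frac{\Phi(s)}{\Phi(s-ia)}. \tag{4.2}$$
The dual variables satisfy the same formulas with $1/a$ in place of $a$.

**Lemma 4.2.** *Multiplication by $\Phi^{-1}$ is an isomorphism $\mathcal D_t\to\mathcal D_{t'}$ that intertwines $\pi_t$ and $\pi_{t'}$ on both algebras.*

*Proof.* Let $\mathcal E=\bigcup_Ce^{C|s|}L^2(\mathbb R)$. Call a holomorphic function on a horizontal strip *moderate* if its product with $e^{-\varepsilon s^2}$ lies in the Hardy space $H^2$ for every $\varepsilon>0$. Let $u,v\in\mathcal E$ and $\alpha\notin\mathbb R$. By the Paley–Wiener theorem, $v=u(\cdot+\alpha)$ in $\mathcal S'$ if and only if $u$ and $v$ are the boundary values of a moderate function on the strip between $\mathbb R$ and $\mathbb R+\alpha$. We apply this criterion after pairing with a test function in the variables other than $s$.

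Let $f\in\mathcal D_t$ and $g=\Phi^{-1}f$. We claim that
$$\pi_{t'}(u)g=\Phi^{-1}\pi_t(u)f. \tag{4.3}$$
This is clear for frozen monomials and for $u=x_j$ with $j\neq k$.

Take $u=x$. Since $xf\in L^2$, the function $f$ is moderate on the strip $0<\operatorname{Im}s<\operatorname{Re}a$. So is $f(s)/\Phi(s-ia)$, because $\Phi$ has no zeros in the closed lower half plane. Taking upper boundary values gives (4.3).

Take $u=x'$. We have $x'^Nf\in L^2$, and likewise for the dual variable. By (4.2), for large $N$ the two functions
$$\Phi(s+iNa)\,g(s),\qquad\Phi(s+iN/a)\,g(s)$$
extend moderately to any given strip $-R<\operatorname{Im}s<0$. For large $N$, the two multipliers are holomorphic on the closed strip. Since $a^2\notin\mathbb Q$, a common zero of the multipliers would be a zero of $\Phi$, so there is none in the closed strip. Hence $g$ itself is moderate there. Its value at $s-ia$ gives (4.3).

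The dual variables are treated in the same way. Since $\mathcal D_t$ is stable under both algebras, (4.3) holds for all polynomials in these generators.

Any $u\in\tilde U$ is Laurent in both seeds. By [BZ, §5], $Zu$ is such a polynomial for some monomial $Z$ in the $x_j$ with $j\ne k$. As $Z$ is invertible on $\mathcal S'$, (4.3) follows for $u$. The same applies to $\tilde U^\vee$.

Thus $\Phi^{-1}\mathcal D_t\subset\mathcal D_{t'}$. For the reverse inclusion, repeat the argument in the variable $-s$. The function $\Phi(-s)^{-1}$ has the same zeros and poles as $\Phi$, and the roles of $x$ and $x'$ are exchanged. ∎

### 4.4. The duality

Taking adjoints replaces $b$ by $\bar b$ and preserves the cluster variables. On $\mathbb R$, the conjugate of $\Phi$ is the reciprocal of the function $\Phi$ for $\bar b$. By Lemma 4.2, the spaces $\mathcal D_t$ for $\bar b$ form a single space $\bar{\mathcal D}$, and its pairing with $L^2$ is compatible with mutation.

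Let $\mathcal T$ be the space of antilinear functionals on $\bar{\mathcal D}$ given by finite sums
$$\phi(g)=\sum_i\langle h_i,u_i^*g\rangle,\qquad h_i\in L^2,\quad u_i\in U\otimes U^\vee .$$
It is a $U\otimes U^\vee$-module. For each seed $t$, restriction to that seed's copy of $\mathcal S$ is a module map $\mathcal T\to\mathcal S'$.

**Lemma 4.3.** *This map induces isomorphisms $\mathcal T[z_t^{-1}]\cong\mathcal S'\cong\mathcal T[(z_t^\vee)^{-1}]$.*

*Proof.* By symmetry it suffices to treat $z_t$. Let $f\in\mathcal H(w)$. Partition $V$ into finitely many cones, on each of which $w(z)\le\ell_\xi(z)-|z|+\text{const}$ for some $\xi\in L$. Cutting $\mathcal Vf$ accordingly shows that $\mathcal S'=T\cdot L^2$. This proves surjectivity.

Now suppose $\phi$ vanishes on $\mathcal S$, and let $g\in\bar{\mathcal D}$. Let $\mathcal K\subset V$ be the cone of vectors with nonnegative mutable coordinates. All cluster monomials of $t$ carry $g$ into $L^2$. By convexity, $e^{2\pi\ell_\xi}\mathcal Vg\in L^2(V)$ for every $\xi\in\mathcal K$. So the truncations $g_R=\mathcal V^*(1_{|z|<R}\mathcal Vg)\in\mathcal S$ satisfy $E(\zeta)g_R\to E(\zeta)g$ in $L^2$ whenever $\operatorname{Re}\zeta\in\mathcal K$.

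For large $N$, each $(z_t^Nu_i)^*$ is a linear combination of such operators $E(\zeta)$. Hence $(z_t^N\phi)(g)=\lim(z_t^N\phi)(g_R)=0$. ∎

**Lemma 4.4.** *Let $z=X_\xi\in U$ and $z^\vee=X^\vee_{\lambda\xi}\in U^\vee$ be cluster monomials of a seed and its dual, with $\lambda>0$. An element of $\mathcal T$ is killed by a power of $z$ if and only if it is killed by a power of $z^\vee$.*

*Proof.* Work in that seed, at the parameter $\bar b$. Let $g\in\bar{\mathcal D}$, and let $u$ be a product of elements of $\tilde U$ and $\tilde U^\vee$. Write $u=\sum u_\gamma$ with $u_\gamma\hat\xi=(\hat\xi+\gamma)u_\gamma$. Apply (4.1) to both factors of $u$. This gives $u_\gamma g=e^{-\zeta_0\hat\xi}g_\gamma$, where $g_\gamma\in\bar{\mathcal D}$ and the constant $\zeta_0$ depends only on $u$.

For $\chi(s)=e^{-\varepsilon s^2+\zeta s}$ with $\varepsilon>0$, we get
$$u\,\chi(\hat\xi)g=\sum_\gamma\chi(\hat\xi+\gamma)e^{-\zeta_0\hat\xi}g_\gamma\in L^2. \tag{4.4}$$
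So $\chi(\hat\xi)g\in\bar{\mathcal D}$ for every $\zeta$. In particular, this vector is divisible in $\bar{\mathcal D}$ by every power of $z^*$. If $z^N\phi=0$, it follows that $\phi(\chi(\hat\xi)g)=0$.

Choose $\zeta$ so that $e^{\zeta\hat\xi}$ is a high power of $(z^\vee)^*$, with $\operatorname{Re}\zeta>\operatorname{Re}\zeta_0$ for the finitely many $u_i^*$ occurring in $\phi$. We have $e^{c\hat\xi}g_\gamma\in L^2$ whenever $\operatorname{Re}c\ge0$. By dominated convergence, we may let $\varepsilon\to0$ in (4.4). Hence that power of $z^\vee$ kills $\phi$. The converse is symmetric. ∎

**Theorem 4.5.** *Suppose the exchange matrix is in $\mathcal P'$. Then $\mathbb F=\operatorname{Hom}_U(-,\mathcal T)$ is a duality from holonomic $U$-modules to holonomic $U^\vee$-modules. Moreover:*

(a) *$(\mathbb FM)_t=\mathbb F(M_t)$ for every seed $t$;*

(b) *$\operatorname{Ext}^i_U(M,N)\cong\operatorname{Ext}^i_{U^\vee}(\mathbb FN,\mathbb FM)$ for all $i$;*

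(c) *a cluster monomial acts locally nilpotently on $M$ if and only if its dual does on $\mathbb FM$;*

(d) *$\mathbb F$ commutes with cluster automorphisms, up to natural isomorphism.*

*Proof.* Since $U$ is Noetherian, $\operatorname{Ext}^i_U(M,-)$ commutes with inverting $z_t^\vee$. By Lemma 4.3,
$$\operatorname{Ext}^i_U(M,\mathcal T)_t=\operatorname{Ext}^i_U(M,\mathcal S')=\operatorname{Ext}^i_T(M_t,\mathcal S').$$
This gives (a). By Theorem 3.5, and by Lemma 4.1 for $U^\vee$, the higher Ext groups vanish and $\mathbb FM$ is holonomic. The same holds for $\mathbb F^\vee=\operatorname{Hom}_{U^\vee}(-,\mathcal T)$. The two evaluation maps are isomorphisms in every chart, hence isomorphisms.

Part (b) follows from the adjunction
$$\operatorname{RHom}_{U^\vee}\big(\mathbb FN,\operatorname{RHom}_U(M,\mathcal T)\big)=\operatorname{RHom}_U\big(M,\operatorname{RHom}_{U^\vee}(\mathbb FN,\mathcal T)\big).$$
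For (c), apply Lemma 4.4 to the images in $\mathcal T$ of finitely many generators.

A cluster automorphism comes from a linear symplectic isomorphism between two seeds of the mutation class. The corresponding metaplectic operator, combined with Lemma 4.2, is an automorphism of $\mathcal T$ that twists both actions accordingly. This proves (d). ∎

## 5. Quantum character varieties of closed surfaces

### 5.1. The skein algebra and its lattices

Mark two points $o_1,o_2$ on $\partial\Sigma$. They divide it into arcs $\beta$ and $\beta'$. Let $\operatorname{Sk}^\circ$ be Muller's skein algebra of curves and arcs on $\Sigma$, with Kauffman variable $\nu=e^{\pi ib^2/2}$ and with $\beta,\beta'$ inverted. We recall the following from [Mu].

A triangulation $\Delta$ has $6g+1$ arcs. Inverting them turns $\operatorname{Sk}^\circ$ into the quantum torus of $\mathbb Z^\Delta$. Its form is $\omega=\Lambda/4$, where
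$$\Lambda(\xi,\eta)=\sum_{h,h'}\operatorname{sgn}(h,h')\,\xi_h\eta_{h'}.$$
The sum runs over pairs of half-edges at a common marked point, and the sign records their order there. Flips are quantum mutations.

The element $\beta\beta'$ is central. Let $\deg_i\xi$ count the ends of $\xi$ at $o_i$, and put
$$L=\{\xi\in\mathbb Z^\Delta:\deg_2\xi=0\},\qquad V=L\otimes\mathbb R\cong\mathbb R^\Delta/\mathbb R(\beta+\beta').$$
Elements of $L$ have even degree at both points, so they are cycles modulo $2$. Let $L_0$ be the kernel of $L\to H_1(S;\mathbb Z/2)$. Put $\kappa=\beta'-\beta\in L_0$.

**Lemma 5.1.** *The form $\omega$ is nondegenerate on $V$, and $L^\vee=L_0$.*

*Proof.* Consider a corner of a triangle, with adjacent sides $a,a'$ and opposite side $c$. Its *corner vector* is $v=a+a'-c$. Let $D^\pm(\eta)$ be the sums of $\eta_h$ over the half-edges at the vertex on either side of this corner. The three corners of the triangle contribute
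$$2(D^+-D^-)+\eta_a-\eta_{a'},\qquad\eta_{a'}+\eta_c,\qquad-\eta_c-\eta_a$$
to $\Lambda(v,\eta)$. Hence
$$\omega(v,\eta)=\tfrac12\big(D^+(\eta)-D^-(\eta)\big). \tag{5.1}$$
For $\eta\in L$ this is an integer, because $D^++D^-$ is even. The corner vectors generate $2\mathbb Z^\Delta$ together with the boundaries of the triangles modulo $2$. Their span therefore contains $L_0$, and so $\omega(L_0,L)\subset\mathbb Z$.

For an interior arc $k$, let $p_k\in L_0$ be the difference of the two corner vectors next to one end of $k$. By (5.1), we can choose its sign so that $\omega(\eta,p_k)=\eta_k$. Let $v_*\in L_0$ be the corner vector at $o_1$ next to $\beta'$. For $\eta\in L$, up to a common sign,
$$\omega(\kappa,\eta)=\tfrac12\deg_1\eta,\qquad\omega(v_*,\eta)=\tfrac12\deg_1\eta-\eta_{\beta'}.$$
The functions $\eta_k$ and $\eta_{\beta'}$ are integral coordinates on $L$. Thus the $p_k$ and $\kappa-v_*$ form a dual basis, up to signs, and they lie in $L_0$. ∎

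We obtain a seed with all $d_k=1$, in which $\xi_k$ is the image of the arc $k$ in $V$. By Lemma 5.1, its Langlands dual is the same seed with lattice $L_0$, taken at $1/b$.

**Lemma 5.2.** *The exchange matrix of this seed is in $\mathcal P'$.*

*Proof.* The argument follows Muller's proof of local acyclicity. We induct over unpunctured surfaces with at least two marked points in each component. In a component that is not a triangle, choose a band joining two distinct boundary edges. In a polygon, take these edges to be nonadjacent. In any other component, take the band to be nonseparating.

The band gives a quadrilateral with two opposite sides on the boundary. Its diagonal is therefore a source or a sink in any triangulation containing the quadrilateral and that diagonal. Deleting this index amounts to cutting along the diagonal, which preserves the hypothesis. ∎

The part of $\operatorname{Sk}^\circ$ with exponents in $L$ contains $U$ and has the same localizations. By Lemma 4.1, it equals $U$. Likewise, $U^\vee$ is the part of $\operatorname{Sk}^\circ$ at $1/b$ with exponents in $L_0$.

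### 5.2. Closing the puncture

Put $K=X_\kappa=\beta'\beta^{-1}$. Let $e$ be the arc based at $o_1$ that encircles the boundary. Let $f$ be the corresponding arc at $o_2$, multiplied by $(\beta\beta')^{-1}$. Both are cluster monomials with exponents in $L_0$.

Let $\lambda$ be the loop parallel to the boundary. Resolving the two crossings of $e$ and $f$ gives, after interchanging them if necessary,
$$KeK^{-1}=q^2e,\qquad KfK^{-1}=q^{-2}f,$$
$$ef=\lambda+q^{-1}K+qK^{-1},\qquad fe=\lambda+qK+q^{-1}K^{-1}.$$
These are the relations of $U_q(\mathfrak{sl}_2)$. A module on which $e$ and $f$ act locally nilpotently is a sum of simple finite-dimensional $U_q(\mathfrak{sl}_2)$-modules, of type $+$ or $-$.

For $j,m\in\mathbb Z/2$, let $\mathcal C(j,m)$ be the category of modules on which $e$ and $f$ are locally nilpotent and the eigenvalues of $K$ lie in $(-1)^jq^{m+2\mathbb Z}$. We use this notation both for the $L$-part and for the $L_0$-part of $\operatorname{Sk}^\circ$. Conjugation by $K$ has eigenvalues in $q^{2\mathbb Z}$ on these algebras. So every module with $e$ and $f$ locally nilpotent is a direct sum of objects of the four categories $\mathcal C(j,m)$.

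**Proposition 5.3.** *There are equivalences, compatible with mapping classes and with holonomicity,*
$$\int_S\operatorname{Rep}_qSL_2\simeq\mathcal C(0,0)\oplus\mathcal C(0,1)\quad\text{over the }L\text{-part},$$
$$\int_S\operatorname{Rep}_qPGL_2\simeq\mathcal C(0,0)\oplus\mathcal C(1,0)\quad\text{over the }L_0\text{-part}.$$

*Proof.* We first identify the algebras, using the Kauffman ribbon structure. For $SL_2$, the algebra $A_\Sigma$ is the stated skein algebra of $\Sigma$ with one boundary edge [Ha, LY]. Lê and Yu embed it in $\operatorname{Sk}^\circ$ by attaching a triangle to that edge [LY]. An end with state $+$ is led to $o_1$. An end with state $-$ is led to $o_2$ and contributes a factor $\beta^{-1}$.

Up to units, this map sends the basis of increasingly stated simple diagrams bijectively to the elements $\gamma\,\beta^{-\deg_2\gamma}$. Here $\gamma$ runs over the simple multicurves with no component $\beta$. These elements form a basis of the part of Muller's algebra with $\beta$ inverted and $\deg_2=0$. Hence $A_\Sigma[K^{-1}]$ is the $L$-part of $\operatorname{Sk}^\circ$.

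By [BBJ1, Theorem 5.14], $A_\Sigma$ is the $2g$-th tensor power of the reflection equation algebra $\mathfrak F=\bigoplus W^*\otimes W$, where $W$ runs over the simple objects. For $PGL_2$ only even highest weights occur. So its moduli algebra is the part of degree zero in $H_1(S;\mathbb Z/2)$, and inverting $K$ gives the $L_0$-part.

Next we close the puncture. By [BBJ2, GJS], $\int_S\operatorname{Rep}_qG$ consists of the $A_\Sigma$-modules in $\operatorname{Rep}_qG$ on which the moment map $\mathfrak F\to A_\Sigma$ acts by the double braiding. On any finite sum of simple objects, $\mathfrak F$ has the same image as the quantum group. So the equivariant structure is determined by the module structure, and the moment map equation makes the two compatible. The category is therefore the full subcategory of $A_\Sigma$-modules whose restriction to $\mathfrak F$ is a sum of simple objects of $\operatorname{Rep}_qG$.

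For $SL_2$, the image of $\mathfrak F$ is generated by the four stated arcs parallel to the boundary. With $K$ inverted, it is generated by $e$, $f$ and $K^{\pm1}$. On the simple object of dimension $N$, the loop $\lambda$ acts by $-q^N-q^{-N}$. So the modules that occur are exactly those of type $+$. This gives the first equivalence.

For $PGL_2$, the algebra $\mathfrak F$ is spanned by the products of an even number of these four arcs. It contains $K^2$ and, up to powers of $K$, the squares of $e$ and $f$. Hence a module in the category has $e$ and $f$ locally nilpotent, and the eigenvalues of $K$ lie in $\pm q^{2\mathbb Z}$. Conversely, the odd-dimensional simple modules of types $+$ and $-$ differ by changing the sign of all four arcs. So they have the same restriction to $\mathfrak F$. This gives the second equivalence.

All these identifications are natural for diffeomorphisms of $\Sigma$ fixing the boundary. Since $K$ is diagonalizable on the modules in question, inverting it affects neither finite generation nor Gelfand–Kirillov dimension. ∎

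In the first equivalence, $m$ is the character of the center of $SL_2$. In the second, $(-1)^j$ is the sign of the boundary holonomy lifted to $SL_2$, which is the class $w_2$.

### 5.3. Proof of Theorem 1.1

By Lemmas 5.1 and 5.2, Theorem 4.5 applies. It gives a duality $\mathbb F$ between holonomic modules over the $L$-part at $b$ and holonomic modules over the $L_0$-part at $1/b$. By part (c), $e$ and $f$ are locally nilpotent on $M$ if and only if $e^\vee$ and $f^\vee$ are locally nilpotent on $\mathbb FM$. It remains to follow the eigenvalues of $K$.

Let $M\in\mathcal C(j,m)$, and let $\varphi\in\mathbb FM$ be an eigenvector of $K^\vee$. By Lemma 4.1, there are a seed $t$ and an eigenvector $v\in M$ of $K$ such that $\varphi(v)$ has nonzero image in $\mathcal S'$. The vector $\kappa$ is frozen, so in every chart
$$K=e^{2\pi b\hat\kappa},\qquad K^\vee=e^{2\pi\hat\kappa/b}.$$

By Lemma 3.1, the image of $\varphi(v)$ is a sum of eigenvectors of $\hat\kappa$. Their eigenvalues have the form $\frac i2(m'b+j'/b)$, with $m'\equiv m$ and $j'\equiv j$ modulo $2$. On such a vector, $K^\vee$ acts by $(-1)^{m'}(q^\vee)^{j'}$. Hence $\mathbb F$ carries $\mathcal C(j,m)$ to the category $\mathcal C(m,j)$ at the dual level, and the same holds for $\mathbb F^\vee$.

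By Proposition 5.3, $\mathbb F$ restricts to the required equivalence, and it exchanges the central character with $w_2$. A mapping class of $S$ lifts to $\Sigma$, where it acts on both algebras by the same cluster automorphism. Equivariance therefore follows from Theorem 4.5(d). ∎
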